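\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\def\C{{\mathbb C}}
\def\Cont{{\rm Cont}}
\def\Diff{{\rm Diff}}
\def\Homeo{{\rm Homeo}}
\def\id{{\rm id}}
\def\KO{\widetilde{KO}}
\def\M{{\mathbb M}}
\def\ph{{\rm ph}}
\def\R{{\mathbb R}}
\def\Symp{{\rm Symp}}
\def\Top{{\rm Top}}
\def\Z{{\mathbb Z}}

\title[$C^0$-rigidity of tightness]{Contact immersions, exotic smoothings, and \\ $C^0$-rigidity of tightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\thispagestyle{plain}

\begin{abstract}
We prove that in every dimension, tightness is preserved by homeomorphisms that are locally uniform limits of contact embeddings.
The proof uses contact immersions to pass from local approximations to a single approximation on any null-homotopic region.
We also show that in every odd dimension at least $41$, closed contact manifolds related by such a homeomorphism need not be diffeomorphic.
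\end{abstract}

\maketitle

\section{Introduction and main result} \label{sec:intro}
Let $(M,\xi)$ be a contact manifold of dimension $2n+1 \ge 3$.
Our manifolds have no boundary, contact structures are cooriented, and contact maps respect coorientations.
Contact embeddings and immersions are always between manifolds of equal dimension.

The subject of $C^0$-contact topology rests on the following counterpart of the Eliashberg--Gromov theorem.

\begin{thm}[$C^0$-rigidity of contact diffeomorphisms \cite{MS14}] \label{thm:ms}
A diffeomorphism of $M$ that is a uniform limit of contact diffeomorphisms is itself contact.
\end{thm}

See \cite{Mu19} for the case of embeddings.
Let $h \colon M \to M'$ be a homeomorphism between contact manifolds.
We say that $h$ is \emph{approximable near} a compact set $K$ if it is a uniform limit of contact embeddings on some neighborhood of $K$.
We call $h$ a \emph{contact homeomorphism} if it is approximable near every point.
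These maps form a pseudogroup, and so they define \emph{topological contact manifolds}, just as their symplectic analogs define topological symplectic manifolds \cite{CZ26}.
It matters that the condition is local: a global limit of contact diffeomorphisms can only exist between manifolds that are contact diffeomorphic to begin with.

Much is known about the action of global limits on submanifolds.
Legendrian and coisotropic submanifolds are studied in \cite{Us21, DS24, AIKL25}, and characteristic foliations of surfaces in \cite{SS25}.
A more basic question is how much of the contact manifold itself is remembered by its topological contact structure.
On the symplectic side, Cristofaro-Gardiner and Zhang \cite{CZ26} showed that a topological symplectic $4$-manifold determines a bi-Lipschitz structure.
Their proof patches local approximations together in the bi-Lipschitz category.
No such patching is known for contact embeddings; compare the discussion of cut-offs in \cite{AIKL25}.

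The first property to test is the dichotomy between tight and overtwisted structures, due to Eliashberg \cite{El89} in dimension three and to Borman, Eliashberg, and Murphy \cite{BEM15} in general.
Our main theorem says that this dichotomy is topological.

\begin{thm}[$C^0$-rigidity of tightness] \label{thm:tight}
Let $h \colon M \to M'$ be a contact homeomorphism, in any dimension.
Then $M$ is tight if and only if $M'$ is tight.
\end{thm}

An overtwisted disc never fits into a Darboux chart, so the approximations provided by the definition need not see it.
We deduce Theorem~\ref{thm:tight} from the fact that approximability is a matter of homotopy theory.

\begin{thm}[Homotopy invariance of approximability] \label{thm:approx}
Let $h \colon M \to M'$ be a contact homeomorphism, and let $U, U_0 \subset M$ be open, with $U$ connected and non-compact.
Suppose that the inclusion $U \to M$ is homotopic to a map with values in $U_0$.
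If $h$ is approximable near every compact subset of $U_0$, then it is approximable near every compact subset of $U$.

In particular, $h$ is approximable near every compact subset of a connected open set whose inclusion into $M$ is null-homotopic.
\end{thm}

Nothing is assumed about the contact structure on $U$.
For example, if $M$ is contractible or a homotopy sphere, then every compact proper subset of $M$ has a neighborhood that admits a smooth contact embedding into $M'$.

The proof never patches two approximations.
In section~\ref{sec:h-principle} we use Gromov's $h$-principle to move a given compact subset of $U$ into $U_0$ through contact immersions.
In section~\ref{sec:rigidity} we pull $h$ back along these immersions, and show that approximability does not change on the way.
The idea of pulling back structures along immersions comes from Kirby's torus trick \cite{Ki69} and Lashof's approach to smoothing theory \cite{La71}.

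One might hope to prove Theorem~\ref{thm:tight} by showing that $M$ and $M'$ are contact diffeomorphic.
In high dimensions this contact Hauptvermutung is false.

\begin{thm}[Failure of the contact Hauptvermutung] \label{thm:haupt}
In every odd dimension at least $41$, there are closed connected contact manifolds that are contact homeomorphic but not diffeomorphic.
\end{thm}

In particular, a contact homeomorphism between closed manifolds need not be a limit of contact diffeomorphisms.
The proof occupies sections~\ref{sec:smoothing} and \ref{sec:haupt}, and is independent of the rest of the paper.
It combines Milnor's topologically trivial vector bundles \cite{Mi64} with the pairing between smoothings and stable homotopy groups studied by Bredon \cite{Br67}.
Exotic families of diffeomorphisms were brought into symplectic topology in \cite{DE15} by cotangent lifts, and in \cite{CKS18} for non-standard symplectic discs.
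Our use of Adams periodicity to produce such families follows \cite{CSS18}.

\section{Gromov's $h$-principle} \label{sec:h-principle}
Denote by $\Cont_0(M)$ the group of time-one maps of compactly supported contact isotopies.
A \emph{formal contact immersion} of a contact manifold $V$ into $M$ is a bundle map $TV \to TM$ that is an isomorphism on each fiber and preserves the contact hyperplanes, their coorientations, and their conformal symplectic structures.

\begin{thm}[{Gromov \cite[Section~3.4.3]{Gr86}, see also \cite[Chapters~15 and 16]{EM02}}] \label{thm:gromov}
Let $V$ and $M$ be contact manifolds of equal dimension, and $A \subset V$ a compact subpolyhedron of positive codimension.
\begin{enumerate}
\item Every formal contact immersion of $V$ into $M$ is homotopic, near $A$, to the derivative of a contact immersion.
\item Two contact immersions that are defined near $A$ and formally homotopic are joined, on a smaller neighborhood of $A$, by a smooth path of contact immersions.
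\end{enumerate}
\end{thm}

The next lemma lets us apply this theorem to arbitrary compact sets.

\begin{lem} \label{lem:compress}
Let $U$ be a connected non-compact contact manifold, and $K \subset U$ compact.
There is a compact subpolyhedron $A \subset U$ of positive codimension such that, for every neighborhood $O$ of $A$, some $\psi \in \Cont_0(U)$ maps $K$ into $O$.
\end{lem}

\begin{proof}
By a \emph{round ball} we mean a closed Euclidean ball about the origin in a Darboux chart for the form $dz + \sum (x_i dy_i - y_i dx_i)$.
The contact vector field $Z = 2z \partial_z + \sum (x_i \partial_{x_i} + y_i \partial_{y_i})$ points out of every such ball.

Choose a connected, relatively compact, open set $U' \supset K$, and cover its closure by the interiors of round balls $B_1, \ldots, B_N \subset U$.
After perturbing the radii, the spheres $\partial B_i$ are in general position and contain none of the centers.
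Let $A$ be their union.
The open set $U' \setminus K$ is non-empty because $U$ is connected and non-compact, and $\Cont_0(U')$ acts transitively on finite subsets of $U'$ of a given cardinality.
Hence there is $\psi_0 \in \Cont_0(U')$ such that $K_0 = \psi_0(K) \subset U'$ contains none of the centers.
Define
\[ K_i = (K_{i-1} \setminus \operatorname{int} B_i) \cup \partial B_i, \qquad i = 1, \ldots, N. \]
These compact sets also avoid the centers, and $K_N \subset A$.

We claim that for every open set $O_i \supset K_i$, some $\psi_i \in \Cont_0(U)$ maps $K_{i-1}$ into $O_i$.
Choose a smaller concentric ball $B' \subset B_i$ with $B_i \setminus \operatorname{int} B' \subset O_i$.
Cutting off the Hamiltonian of $Z$ gives a contact vector field that equals $Z$ on $B'$ and is supported in the interior of $B_i$.
Its trajectories cannot enter $B'$ from outside, and it expels the compact set $K_{i-1} \cap B'$ from $B'$ in finite time.
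Its flow at a large time is the required map.

Now put $O_N = O$, and choose $\psi_i$ and $O_{i-1} = \psi_i^{-1}(O_i)$ by descending induction.
Then $\psi = \psi_N \circ \cdots \circ \psi_0$ maps $K$ into $O$.
\end{proof}

\begin{pro} \label{pro:regular}
Let $U, U_0 \subset M$ be as in Theorem~\ref{thm:approx}, and $K \subset U$ compact.
There are $\psi \in \Cont_0(U)$, an open neighborhood $V \subset U$ of $\psi(K)$, and a smooth path of contact immersions $j_t \colon V \to M$, such that $j_0$ is the inclusion and $j_1(V) \subset U_0$.
\end{pro}

\begin{proof}
By the homotopy lifting property, the given homotopy $U \times [0,1] \to M$ is covered by a homotopy of formal contact immersions that starts at the derivative of the inclusion.
It ends at a formal contact immersion into $U_0$.
Let $A$ be as in Lemma~\ref{lem:compress}.
Part (1) of Theorem~\ref{thm:gromov}, with target $U_0$, gives a contact immersion $j_1$ of a neighborhood of $A$ into $U_0$ that is formally homotopic in $M$ to the inclusion.
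Part (2), with target $M$, gives the path $j_t$ on a neighborhood $V$ of $A$.
Finally, Lemma~\ref{lem:compress} gives $\psi$.
\end{proof}

\section{$C^0$-rigidity of tightness} \label{sec:rigidity}
We begin with a standard observation.
Suppose that embeddings $f_k \colon O \to M'$ of an open set $O \subset M$ converge uniformly to a homeomorphism $h$ onto $h(O)$.
If $B \subset O$ is a small closed ball about $x$, then for large $k$ the sphere $f_k(\partial B)$ has degree $\pm 1$ about all points of a fixed neighborhood of $h(x)$, so these points lie in $f_k(B)$.
Consequently, each compact subset of $h(O)$ lies in $f_k(O)$ for large $k$, and $f_k^{-1}$ converges to $h^{-1}$ uniformly on it.
In particular, the inverse of a contact homeomorphism is a contact homeomorphism.

\begin{lem} \label{lem:isotopy}
Let $h \colon M \to M'$ be a contact homeomorphism, $K \subset M$ compact, and $\varphi \in \Cont_0(M)$.
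Then $h$ is approximable near $K$ if and only if it is approximable near $\varphi(K)$.
\end{lem}

\begin{proof}
We first show that $h \varphi^{-1} h^{-1}$ is a uniform limit of contact diffeomorphisms of $M'$ with supports in a fixed compact set.
Cover $M$ by open sets on which $h$ is a uniform limit of contact embeddings.
By the fragmentation lemma \cite{Ba97, Ry10}, $\varphi^{-1}$ is a finite product of contact diffeomorphisms, each compactly supported in a member of the cover.
It suffices to treat one factor $g$, supported in a set $O$ on which $h = \lim f_k$.
The map $f_k g f_k^{-1}$, extended by the identity, is a contact diffeomorphism of $M'$.
Let $C \subset O$ be a compact neighborhood of the support of $g$.
For large $k$ this map is supported in $h(C)$, and by the observation above it converges uniformly to $h g h^{-1}$.

Now write $h = (h \varphi^{-1} h^{-1}) \circ h \circ \varphi$.
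If $h$ is approximable near $\varphi(K)$, then approximating the first two factors shows that $h$ is approximable near $K$.
The converse follows by symmetry.
\end{proof}

Fix a contact homeomorphism $h \colon M \to M'$, and let $j \colon V \to M$ be a contact immersion.
Since $h \circ j$ is a local homeomorphism, the topological manifold $V$ carries a unique second smooth structure and contact structure for which $h \circ j$ is a contact immersion.
Denote the resulting contact manifold by $V_j$, and the identity map by
\[ h_j \colon V \to V_j. \]
Locally $j$ and $h \circ j$ identify $h_j$ with $h$, so $h_j$ is a contact homeomorphism.
If $j$ is the inclusion of an open set, then $h_j$ is just the restriction of $h$.

\begin{lem} \label{lem:pullback}
Suppose that $h$ is approximable near every compact subset of $j(V)$.
Then $h_j$ is approximable near every compact set $K \subset V$.
\end{lem}

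\begin{proof}
Let $O$ be a relatively compact open neighborhood of $K$, and let $f_k$ be contact embeddings that converge uniformly to $h$ near $j(\overline O)$.
Fix distance functions on $V$ and $M'$.
For small $r > 0$, the map $h \circ j$ is injective on the $2r$-ball about each $x \in \overline O$, and the image of the $r$-ball contains a ball about $h(j(x))$ whose radius is independent of $x$.
Thus for large $k$ there is a unique continuous map $\tilde f_k \colon O \to V_j$ that is $r$-close to the identity and satisfies $h \circ j \circ \tilde f_k = f_k \circ j$.
It is a contact immersion, and $\tilde f_k \to h_j$ uniformly.

Suppose that $\tilde f_k(x) = \tilde f_k(y)$.
Then $x$ and $y$ are at distance less than $2r$, and $f_k(j(x)) = f_k(j(y))$.
Since $f_k$ is injective, $j(x) = j(y)$, and so $x = y$.
Therefore $\tilde f_k$ is an embedding.
\end{proof}

The following proposition is the key step.

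\begin{pro} \label{pro:invariance}
Let $j_t \colon V \to M$, $0 \le t \le 1$, be a smooth path of contact immersions, and $K \subset V$ compact.
Then $h_{j_0}$ is approximable near $K$ if and only if $h_{j_1}$ is.
\end{pro}

\begin{proof}
We show that approximability of $h_{j_t}$ near $K$ is a locally constant property of $t$.
Fix $t$ and a relatively compact open neighborhood $O$ of $K$.
Since $j_t$ is a local diffeomorphism, for $s$ near $t$ there is a smooth family of contact embeddings $\varphi_s$ of a neighborhood of $\overline O$ into $V$, with $\varphi_t$ the inclusion and
\[ j_s = j_t \circ \varphi_s. \]
Cutting off the generating Hamiltonians, we may extend $\varphi_s|_O$ to an element of $\Cont_0(V)$, which we still denote by $\varphi_s$.

On $O$ we have $h \circ j_s = (h \circ j_t) \circ \varphi_s$.
So $\varphi_s \colon O \to \varphi_s(O)$ is a contact diffeomorphism in two senses: for the original structure of $V$, and also as a map from an open subset of $V_{j_s}$ to an open subset of $V_{j_t}$.
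These two diffeomorphisms identify $h_{j_s}|_O$ with $h_{j_t}|_{\varphi_s(O)}$.
Hence $h_{j_s}$ is approximable near $K$ if and only if $h_{j_t}$ is approximable near $\varphi_s(K)$.
By Lemma~\ref{lem:isotopy}, applied to the contact homeomorphism $h_{j_t}$, this holds if and only if $h_{j_t}$ is approximable near $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $K \subset U$ be compact, and take $\psi$ and $j_t \colon V \to M$ from Proposition~\ref{pro:regular}.
By Lemma~\ref{lem:pullback}, $h_{j_1}$ is approximable near $\psi(K)$.
By Proposition~\ref{pro:invariance}, so is $h_{j_0} = h|_V$.
By Lemma~\ref{lem:isotopy}, $h$ is approximable near $K$.

If the inclusion of $U$ is null-homotopic, then $U$ is non-compact, because the identity map of a closed manifold is not null-homotopic.
We may then take for $U_0$ a neighborhood of the point to which $U$ contracts, so small that $h$ is a uniform limit of contact embeddings on it.
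\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Suppose that $M$ is overtwisted.
By definition \cite{El89, BEM15}, it contains a piecewise smooth embedded $2n$-disc $D$ along which the germ of the contact structure is that of the model overtwisted disc.
A small connected neighborhood of $D$ can be deformed into $D$ within $M$, so its inclusion is null-homotopic.
By Theorem~\ref{thm:approx}, some neighborhood of $D$ admits a smooth contact embedding into $M'$.
The image of $D$ is an overtwisted disc in $M'$.
For the converse, use $h^{-1}$.
\end{proof}

\section{Smoothing classes} \label{sec:smoothing}
We now turn to Theorem~\ref{thm:haupt}.
Let $\Top(m)$ be the group of homeomorphisms of $\R^m$ that fix the origin, and $\Top/O$ the fiber of $BO \to B\Top$.
The latter is an infinite loop space.
Brackets denote pointed homotopy classes, and $V^+$ is the one-point compactification of $V$.
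The members of a family of compactly supported maps are understood to have their supports in a common compact set.

\begin{thm}[{Kirby--Siebenmann \cite[Essay~IV]{KS77}}] \label{thm:ks}
Let $V$ be a smooth manifold of dimension at least $5$.
Compactly supported concordance classes of smooth structures that agree with the given one outside a compact set correspond bijectively to $[V^+, \Top/O]$, with the given structure corresponding to zero.
The bijection is natural under open embeddings, and the image of a class in $\KO(V^+)$ is the difference of the two tangent bundles.
\end{thm}

We use the version for families \cite[Essay~V]{KS77}, \cite{BL74}.
Let $X$ be a pointed finite complex, $W$ a smooth manifold, and $y \colon X \to \Diff_c(W)$ a pointed map together with a null-homotopy $y_{x,s}$ in $\Homeo_c(W)$.
Here $y_{x,s} = \id$ for $s \le 0$ and $y_{x,s} = y_x$ for $s \ge 1$.
These data determine a \emph{smoothing class}
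\[ \sigma(y) \in [X \wedge S^1 \wedge W^+, \Top/O]. \]
For a smooth family over a closed manifold $Q$ (take $X = Q^+$), it is the class of the structure on $Q \times \R \times W$ pulled back by $(x,s,w) \mapsto (x,s,y_{x,s}(w))$.
It has the following properties.
\begin{enumerate}
\item[(a)] It is natural in $X$, and invariant under homotopies of the data.
\item[(b)] If $E \colon W \to W'$ is an open embedding and $E_* y$ is the conjugate family extended by the identity, then $\sigma(E_* y)$ is the pull-back of $\sigma(y)$ by the collapse map $(W')^+ \to W^+$.
\item[(c)] If $W$ is parallelized, the image of $\sigma(y)$ in $KO$-theory is, up to sign, the stable class of the derivative $dy \colon X \wedge W^+ \to O$.
\end{enumerate}
For $W = \R^m$ the null-homotopy involves no choice, since $\Homeo_c(\R^m)$ is contractible by the Alexander trick.

Write $\M^d = S^{d-1} \cup_7 e^d$ for the mod $7$ Moore space, so that $\KO(\M^{4i}) = \Z/7$.
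Recall that $\pi_{24}(S^{13})$ is the stable $11$-stem $\Z/504$, and equals the image of the $J$-homomorphism.

\begin{lem} \label{lem:ktheory}
Let $\tau \colon \M^{20} = \M^7 \wedge S^{13} \to \Top/O$ have non-zero image in $\KO(\M^{20})$, and let $\mu \in \pi_{24}(S^{13})$ have order divisible by $7$.
Then $\tau \circ (1 \wedge \mu) \in [\M^{31}, \Top/O]$ is non-zero.
\end{lem}

\begin{proof}
Localize at $7$.
Oriented topological bundles have natural multiplicative Thom classes in $KO[\frac12]$, due to Sullivan, whose Pontryagin characters are given by the inverse of the $L$-class \cite[Chapter~5]{MM79}.
Comparing this Thom class with its image under the Adams operation $\psi^3$ defines an exponential characteristic class $\rho = 1 + \theta$ with values in $1 + \KO$.
It equals $1$ on topologically trivial bundles, and for a vector bundle with Pontryagin roots $x_j$,
\[ \ph\, \rho = \prod_j \frac{\tanh 3x_j}{3 \tanh x_j}. \]
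On a suspension all products vanish.
There $\theta$ is additive, and by the power series of $\log (\tanh x / x)$ it multiplies the degree $4i$ component of $\ph$ by
\[ \ell_i = - (3^{2i} - 1) \, 2^{2i} \, (2^{2i-1} - 1) \, \frac{B_{2i}}{2i}. \]
From $B_{10} = 5/66$, $B_{16} = -3617/510$, $2^9 - 1 = 7 \cdot 73$, and $2^{15} - 1 = 7 \cdot 4681$, we obtain
\[ \ell_5 \equiv 4 \cdot 7, \qquad \ell_8 \equiv 2 \cdot 7 \pmod{49}. \]

Let $C = S^{13} \cup_\mu e^{25}$ and $D = S^7 \wedge C = S^{20} \cup e^{32}$.
The group $\KO(D)$ has a basis $a, b$ with $\ph\, a = u_{20} + e\, u_{32}$ and $\ph\, b = u_{32}$, where $u_{20}, u_{32}$ are the cohomology generators.
The coefficient $e$ represents the $e$-invariant of $\mu$ up to a unit, and so has $7$-adic valuation $-1$ \cite{Ad66}.
We get
\[ \theta(a) = \ell_5 \, a + e (\ell_8 - \ell_5) \, b, \qquad \theta(b) = \ell_8 \, b. \]
Thus modulo $7$, $\theta(b)$ vanishes and $\theta(a)$ is a unit multiple of $b$.

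Suppose that $\tau \circ (1 \wedge \mu) = 0$.
Then $\tau$ extends over $\M^7 \wedge C$, and gives a topologically trivial class in $\KO(\M^7 \wedge C)$ with non-zero restriction to $\M^{20}$.
Since $\KO(S^{19}) = \KO(S^{31}) = 0$, the pinch map $\M^7 \wedge C \to D$ identifies $\KO(\M^7 \wedge C)$ with $\KO(D)/7$.
Our class is therefore the pull-back of some $ka + lb$ with $k \not\equiv 0$ modulo $7$.
By naturality $\theta$ does not vanish on it, contradicting topological triviality.
\end{proof}

\begin{pro} \label{pro:family}
There is a pointed map $f \colon \M^6 \to \Symp_c(\R^{24})$ whose smoothing class $\sigma(f) \in [\M^{31}, \Top/O]$ is non-zero.
\end{pro}

\begin{proof}
\emph{Step 1: diffeomorphisms of $\R^{12}$.}
Milnor \cite[Lemma~9.1]{Mi64} showed that a non-zero element of $\KO(\M^8)$ is topologically trivial.
It lifts to $\Top/O$, and further to $\Top(11)/O(11)$, since this space maps to $\Top/O$ by a $12$-connected map \cite[Essay~V, \S 5]{KS77}.
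Precompose the lift with the Adams map $\M^{20} \to \M^8$, which exists in these dimensions and induces an isomorphism in $K$-theory \cite{Ad66, CN86}.
Then map to $\Top(12)/O(12)$ and take the adjoint.
Morlet's equivalence
\[ \Diff_c(\R^{12}) \simeq \Omega^{13} (\Top(12)/O(12)) \]
identifies the derivative with the connecting map to $\Omega^{12} O(12)$; see \cite{BL74}, \cite[Essay~V]{KS77}, and \cite{CSS23}.
We obtain $\varphi \colon \M^7 \to \Diff_c(\R^{12})$ whose derivative $d\varphi \colon \M^{19} \to GL(12)$ is homotopic to a map
\[ A \colon \M^{19} \to O(11) \]
that is null-homotopic in $\Top(11)$, and whose stable class $\nu \in \KO(\M^{20})$ is non-zero.
Since $\M^7 = \M^6 \wedge S^1$, we regard $\varphi$ as a family of smooth loops $\varphi_{x,t}$, with $x \in \M^6$ and $t \in [0,1]$.

\emph{Step 2: cutting off the cotangent lift.}
Let
\[ W = \{ (q,\zeta) \in T^* \R^{12} : \zeta \ne 0 \} = \R^{12} \times S^{11} \times \R, \]
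with coordinates $q$, $v = \zeta / |\zeta|$, and $r = \log |\zeta|$.
Let $H_{x,t}$ be the fiberwise linear Hamiltonian of the cotangent lift of $\varphi_{x,t}$, and let $\chi(r)$ equal $0$ for $r \ll 0$ and $1$ for $r \gg 0$.
Let $y_x$ be the time-one map of $\chi H_{x,t}$.
It is the identity for $r \ll 0$ and for large $|q|$, where the Hamiltonian vanishes, and also for $r \gg 0$, because $\varphi_{x,t}$ is a loop.
This defines $y \colon \M^6 \to \Symp_c(W)$.

To find the smooth homotopy class of $y$, let $G$ be the group of diffeomorphisms of $W$ that commute with translations in $r$ and are the identity for large $|q|$.
Given a loop in $G$, consider the time-dependent vector fields that generate this loop for $r \gg 0$, and vanish for $r \ll 0$ and for large $|q|$.
They form a convex set, and their time-one maps have compact support.
So the homotopy class of $y$ in $\Diff_c(W)$ depends only on the homotopy class in $G$ of the family of loops
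\[ (q,\zeta) \mapsto (\varphi_{x,t}(q), (d\varphi_{x,t}(q))^{-T} \zeta). \]
We may therefore replace $(d\varphi)^{-T}$ by the homotopic map $A$, and choose the cut-off as we like.
It follows that $y$ is homotopic to
\begin{equation} \label{eq:twist}
(q,v,r) \mapsto \big( \varphi_{x,\chi(r)}(q), \, A_{x,\chi(r)}(q) \, v, \, r \big).
\end{equation}

This family is null-homotopic in $\Homeo_c(W)$: apply the Alexander trick to $\varphi$, and contract $A$ in $\Top(11)$, which acts on $S^{11} = \R^{11} \cup \infty$.
Fix such a null-homotopy, so that $\sigma(y)$ is defined.
Let $v_0$ be a pole fixed by $O(11)$.
The inclusion of $\R^{12} \times \{v_0\} \times \R$ defines a map $i \colon S^{13} \to W^+$, and we set
\[ \tau = \sigma(y) \circ (1 \wedge i) \in [\M^{20}, \Top/O]. \]
The maps (\ref{eq:twist}) preserve $\R^{12} \times \{v_0\} \times \R$.
Along it, their derivative is block triangular with diagonal blocks $d\varphi$, $A$, and $1$.
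By (c), the image of $\tau$ in $\KO(\M^{20})$ is $\pm 2\nu \ne 0$.

\emph{Step 3: two embeddings into $\R^{24}$.}
Exchanging base and fiber identifies $W$ symplectically with $T^*(\R^{12} \setminus 0) = T^* S^{11} \times \C$.
By the Gromov--Lees $h$-principle \cite{Gr86, EM02}, there are Lagrangian immersions $\iota_0, \iota_1 \colon S^{11} \to \C^{11}$ whose complexified derivatives differ by a generator $\gamma$ of $\pi_{11} U(11) = \Z$.
We may assume that both have only finitely many double points.
Extend $\iota_k$ to a symplectic immersion of a neighborhood of the zero section of $T^* S^{11}$, and take the product with the identity of $\C$.
Precompose with the time-one map of the Hamiltonian $\beta_k \cdot \operatorname{Im} w$, where $w \in \C$ and $\beta_k \colon S^{11} \to \R$ separates the two preimages of each double point.
The result is injective on $S^{11} \times 0$, and hence a symplectic embedding near this sphere.
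Precomposing further with a Liouville contraction, we obtain conformally symplectic embeddings $E_0, E_1$ into $\R^{24}$ of a tube about $S^{11} \times 0$ that contains the supports of $y$ and of its null-homotopy.
Put
\[ f_k = (E_k)_* y \colon \M^6 \to \Symp_c(\R^{24}). \]

By (b), $\sigma(f_k) = \sigma(y) \circ (1 \wedge c_k)$, where $c_k \in \pi_{24}(W^+)$ is the collapse map of $E_k$.
Both collapse maps have degree one on the top cell of $W^+ \simeq S^{13} \vee S^{24}$, so $c_1 - c_0 = i \circ \mu$ for some $\mu \in \pi_{24}(S^{13})$.
The composite of $c_k$ with the projection $W^+ \to S^{13}$ is the Pontryagin--Thom class of the framed sphere $E_k(S^{11} \times 0)$.
The two stable framings differ by the image of $\gamma$ in $\pi_{11} O$, which is a generator.
Hence $\mu = \pm J(\gamma)$ has order $504 = 7 \cdot 72$.
By Lemma~\ref{lem:ktheory},
\[ \sigma(f_1) - \sigma(f_0) = \tau \circ (1 \wedge \mu) \ne 0, \]
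and one of $f_0$, $f_1$ has the required property.
\end{proof}

\section{Failure of the contact Hauptvermutung} \label{sec:haupt}
We use the family $f$ to change the smooth structure of a contact nilmanifold.
After rescaling, assume that it is supported in the ball $U = \{ |u| < \frac12 \} \subset \R^{24}$.

Let $N$ be the quotient of $\R^3$ by the affine maps
\[ (p_1,p_2,p_3) \mapsto (p_1 + 1, p_2, p_3 + 7 p_2), \quad (p_1, p_2 + 1, p_3), \quad (p_1, p_2, p_3 + 1). \]
It is a circle bundle over $T^2$ with Euler number $\pm 7$.
Let $a \in H^2(N;\Z/7)$ be the pull-back of the fundamental class of $T^2$.
By the Gysin sequence, $a$ is non-zero and is the Bockstein of a class in $H^1(N;\Z/7)$.
The map $\M^6 \to K(\Z/7,5)$ is $7$-connected, so the product of this class with the fundamental class of $T^4$ is induced by a map $w \colon N \times T^4 \to \M^6$.
Thus $w$ pulls back a generator of $H^6(\M^6;\Z/7)$ to $a \times [T^4]$.

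Fix $j \ge 0$, and put $P' = N \times T^4 \times T^j$ and $P = P' \times S^1$.
The manifold $P$ is a quotient of $\R^d$, $d = 8 + j$, by a group of integral affine maps.
We write $p = (p',s)$ for its coordinates.
We compose $f \circ w$ with the projection from $P'$, smooth the resulting family, and denote it by $f_{p'}$.

On $\R^d \times \R^d \times \R^{24} \times \R$, with coordinates $(p,\eta,u,z)$, consider the contact form
\[ \alpha = dz + \eta \cdot dp + \textstyle\sum_{i=1}^{12} u_{2i-1} \, du_{2i}. \]
It is invariant under the cotangent lifts of the affine maps defining $P$, and under
\begin{gather*}
(\eta, z) \mapsto (\eta + m, z - m \cdot p) \quad (m \in \Z^d), \qquad z \mapsto z + \tfrac17, \\
(u_{2i-1}, z) \mapsto (u_{2i-1} + 1, z - u_{2i}), \qquad u_{2i} \mapsto u_{2i} + 1.
\end{gather*}
These maps generate a lattice in the nilpotent Lie group obtained by allowing real parameters, and this Lie group acts simply transitively.
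The quotient $M_0$ is therefore a closed contact nilmanifold, of dimension $2d + 25 = 41 + 2j$.
It fibers over $P \times T^{24}$.
Over $U \subset T^{24}$ we add a quadratic function of $u$ to $z$, so that $\alpha = dz + \eta \cdot dp + \lambda$, with $\lambda$ the radial Liouville form.

Let $g_p \in \Symp_c(U)$ be a smooth family over an open subset of $P$, and put $\Gamma(p,u) = g_p(u)$.
Let $S_g(p,\cdot)$ be the compactly supported primitive of $g_p^* \lambda - \lambda$.
The form $\kappa_g = \Gamma^* \lambda - \lambda - dS_g$ vanishes on vectors tangent to $U$, so $\kappa_g(p,u) \in T_p^* P$.
Then
\begin{equation} \label{eq:lift}
\hat g (p,\eta,u,z) = \big( p, \, \eta - \kappa_g(p,u), \, g_p(u), \, z - S_g(p,u) \big),
\end{equation}
extended by the identity for $u \notin U$, is a diffeomorphism of the corresponding part of $M_0$ that preserves $\alpha$.
For a smooth function $\varepsilon(p)$ with values in $(0,1]$, define the rescaled family $g^\varepsilon_p(u) = \varepsilon \, g_p(u/\varepsilon)$.
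Since $\lambda$ is radial,
\begin{equation} \label{eq:scale}
S_{g^\varepsilon}(p, \varepsilon u) = \varepsilon^2 S_g(p,u), \qquad
\kappa_{g^\varepsilon}(p, \varepsilon u) = \varepsilon^2 \kappa_g(p,u) - 2 \varepsilon S_g(p,u) \, d\varepsilon.
\end{equation}

Now for $|s| < \frac12$, let
\[ g_{(p',s)} = \id \ \text{ if } s \le 0, \qquad g_{(p',s)} = f_{p'}^{\,s} \ \text{ if } s > 0. \]
By (\ref{eq:scale}), $S_g$ and $\kappa_g$ tend to zero uniformly as $s \to 0$.
So $\hat g$ is a homeomorphism of the region $\{ |s| < \frac12 \} \subset M_0$, and it is a contact diffeomorphism away from $\{ s = 0 \}$.
Let $M_1$ be the topological manifold $M_0$, with the original smooth and contact structures on $\{ s \ne 0 \}$, and with the structures pulled back by $\hat g$ on $\{ |s| < \frac12 \}$.
These agree on the overlap, so $M_1$ is a smooth closed contact manifold.

\begin{lem} \label{lem:homeo}
The identity map $M_0 \to M_1$ is a contact homeomorphism.
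\end{lem}

\begin{proof}
We must approximate $\hat g$ near each point of $\{ s = 0 \}$.
Let $D \subset P'$ be a small closed ball.
Since $\M^6$ is connected and $f$ is pointed, there is a smooth family $k_{p',t} \in \Symp_c(U)$, for $p' \in D$ and $t \in \R$, that equals $\id$ for $t \le 0$ and $f_{p'}$ for $t \ge 1$.
For small $\delta > 0$, choose a smooth function $\varepsilon(s)$ with $|\varepsilon'| \le 1$, such that $\varepsilon(s) = s$ for $s \ge \delta$ and $0 < \varepsilon(s) \le \delta$ for $s \le \delta$.
The smooth family $(k_{p',s/\delta})^{\varepsilon(s)}$ agrees with $g$ unless $0 \le s \le \delta$.
In that range it moves points by $O(\delta)$, and by (\ref{eq:scale}) its functions $S$ and $\kappa$ are $O(\delta^2)$ and $O(\delta)$, respectively.
Its lift (\ref{eq:lift}) is thus a contact diffeomorphism that converges uniformly to $\hat g$ over $D \times (-\frac12, \frac12)$ as $\delta \to 0$.
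\end{proof}

\begin{lem} \label{lem:class}
The smooth structure $M_1$ is not concordant to $M_0$.
\end{lem}

\begin{proof}
Multiplying $\kappa_g$ and $S_g$ in (\ref{eq:lift}) by a parameter in $[0,1]$ gives a concordance from $M_1$ to the structure defined in the same way by the map $(p,\eta,u,z) \mapsto (p,\eta,g_p(u),z)$.
The region $\{ |s| < \frac12, \ u \in U \}$ is a product $Q \times (-\frac12, \frac12) \times U$ with $Q$ closed, and $g$ is the Alexander null-homotopy of $f$.
By (a) and Theorem~\ref{thm:ks}, the class of $M_1$ is therefore $c^* \sigma(f)$.
Here
\[ c \colon M_0 \to \M^6 \wedge S^1 \wedge S^{24} = \M^{31} \]
is given by $(w,s,u)$ on this region, and collapses its complement.

As $\sigma(f) \ne 0$ and $\Top/O$ is an infinite loop space, it suffices to find a stable map $\M^{31} \to M_0^+$ whose composite with $c$ is an equivalence.
A stable self-map of $\M^{31}$ is an equivalence if it is non-zero on $H_{31}(\,\cdot\,;\Z/7)$.
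So we need an element of the mod $7$ stable homotopy group $\pi_{31}^s(M_0^+;\Z/7)$ on which the pull-back of the top class of $\M^{31}$ does not vanish.

The submanifold $\{ \eta = 0 \}$ of $M_0$ is $P \times H$, where $H$ is the circle bundle over $T^{24}$ with fiber coordinate $z$.
Adding up the fiber coordinates defines a map $N^{12} \to H$ that covers the identification $(T^2)^{12} = T^{24}$; explicitly, $z = -\frac17 \sum p_3^{(i)}$.
We obtain a map
\[ N \times T^4 \times S^1 \times N^{12} \to M_0, \]
under which the top class of $\M^{31}$ pulls back to $\pm \, a \times [T^5] \times a \times \cdots \times a$.
The mod $7$ Moore spectrum has no homotopy in degrees $1$ through $10$, so the Hurewicz map $\pi_*^s(\,\cdot\,;\Z/7) \to H_*(\,\cdot\,;\Z/7)$ is onto for $N^+$ and for $(T^5)^+$.
Choose classes on which $a$ and $[T^5]$ do not vanish.
The Moore spectrum is a ring spectrum, and the external product of these classes is the required element.
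\end{proof}

The last ingredient is the topological rigidity of nilmanifolds.

\begin{thm}[{Farrell--Hsiang \cite{FH83}, see also \cite[\S 15B]{Wa99}}] \label{thm:fh}
Let $V$ be a closed nilmanifold of dimension at least $5$.
A self-homotopy equivalence of $V \times [0,1]$ that restricts to a homeomorphism of the boundary is homotopic, relative to the boundary, to a homeomorphism.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:haupt}]
By Lemma~\ref{lem:homeo}, $M_0$ and $M_1$ are contact homeomorphic.
Suppose that $k \colon M_0 \to M_1$ is a diffeomorphism, and view it as a homeomorphism of $M_0$.
By Malcev's theorem, every automorphism of $\pi_1(M_0)$ is induced by a diffeomorphism of $M_0$.
Since $M_0$ is aspherical, we may thus assume that $k$ is homotopic to the identity.
Theorem~\ref{thm:fh} gives a homeomorphism of $M_0 \times [0,1]$ that restricts to the identity at one end and to $k$ at the other.
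Pulling back the smooth structure $M_1 \times [0,1]$ by it yields a concordance between $M_1$ and $M_0$.
This contradicts Lemma~\ref{lem:class}.
\end{proof}

We close with a remark on topological contact manifolds that are not assumed to be smooth.
Call such a manifold overtwisted if one of its open subsets is contact homeomorphic to a smooth overtwisted manifold, and tight otherwise.
Theorem~\ref{thm:tight}, applied to open subsets, shows that this extends the usual definition.
Our methods do not decide whether contact homeomorphisms also preserve symplectic fillability, and we do not claim that the bound $41$ in Theorem~\ref{thm:haupt} is optimal.

\end{document}
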